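\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\pa}{\partial}
\newcommand{\vep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bw}{\mathbf{w}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Instability of ion-acoustic shocks]{Instability of ion-acoustic shocks beyond the critical Mach number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
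We study planar shock profiles of arbitrary strength for the Navier-Stokes-Poisson system with Boltzmann electrons. For cold or slightly warm ions and weak dissipation, their behaviour changes at Sagdeev's critical Mach number $M_c\approx1.585$. Below $M_c$ the ion density stays bounded. Above $M_c$ it concentrates on a charged sheet, and this sheet buckles: in two and three dimensions the linearized problem has an unstable eigenvalue of the order of the inverse viscosity, whose leading coefficient we compute, and the profile is nonlinearly unstable. In particular, for any fixed viscosity and Debye length, every sufficiently strong cold-ion shock is unstable.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An ion-acoustic shock forms when the steepening of a sound wave in a plasma is arrested by viscosity and by the dispersion due to charge separation. Weak shocks of this kind were constructed and proved stable by Duan, Liu and Zhang \cite{DLZ}. For strong shocks there is a classical obstruction, found by Sagdeev \cite{Sag}: a collisionless plasma with cold ions carries no smooth solitary wave at Mach numbers above $M_c\approx1.585$. This paper determines what a viscous shock profile looks like beyond that limit, and proves that it is unstable to transverse perturbations.

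\subsection{Equations of motion}

The ion density $n$, the ion velocity $\bu$ and the electric potential $\phi$ satisfy
\begin{equation}\label{nsp}
\left\{\begin{aligned}
&\pa_tn+\dv(n\bu)=0,\\
&n(\pa_t\bu+\bu\cdot\nabla\bu)+T\nabla n=\mu\CL\bu-n\nabla\phi,\qquad \CL=\beta\Delta+(1-\beta)\nabla\dv,\\
&-\lambda^2\Delta\phi=n-e^{\phi}.
\end{aligned}\right.
\end{equation}
Here $T\ge0$ is the ion temperature, $\mu>0$ the longitudinal viscosity and $\lambda>0$ the Debye length. The fixed number $\beta\in(0,1]$ is the ratio of shear to longitudinal viscosity. A three-dimensional Newtonian fluid with nonnegative bulk viscosity has $\beta\le3/4$. For planar flows, \eqref{nsp} is the system of \cite{DLZ}. We work with two space variables $(x,z)$. Since two-dimensional solutions also solve the three-dimensional system, the instability results hold there too.

\subsection{Existence of shock profile}

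In the frame of the shock, normalize the upstream state at $x=-\infty$ to $n=1$, $\bu=(M,0)$, $\phi=0$. Thus $M$ is the Mach number relative to the sound speed of cold ions. A compressive shock requires $M^2>1+T$, and its downstream density is $M^2/(1+T)$. Put
\[
\vep=\frac1{M^2},\qquad m=\frac\mu\lambda,\qquad \de=\vep m,\qquad R=\frac{M^2}{m^2}=\frac{\vep}{\de^2}.
\]
We measure length in units of $\lambda/M$ and time in units of $\mu/M^2$, and we set $n=M^2N$, $\bu=(M/m)\bw$, $\phi=\psi+2\ln M$. Then \eqref{nsp} becomes
\begin{equation}\label{scaled}
\left\{\begin{aligned}
&\pa_tN+\dv(N\bw)=0,\\
&RN(\pa_t\bw+\bw\cdot\nabla\bw)+T\nabla N=\CL\bw-N\nabla\psi,\\
&-\Delta\psi=N-e^\psi .
\end{aligned}\right.
\end{equation}
These units are used from now on. A \emph{profile} is a smooth steady solution $(N,(w,0),\psi)(x)$ with $N>0$, whose derivatives vanish at infinity, such that
\[
[N,w,\psi](-\infty)=[\vep,m,\ln\vep],\qquad [N,w,\psi](+\infty)=\Big[\frac1{1+T},(1+T)\de,-\ln(1+T)\Big].
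\]

\begin{proposition}\label{prop.ex}
A profile exists whenever $T\ge0$, $\mu,\lambda>0$ and $M^2>1+T$. Every profile approaches its end states exponentially, together with all derivatives.
\end{proposition}

This is a preliminary fact, which we prove by the index method of Conley and Smoller \cite{Con,Smo}. The results below hold for every profile, so uniqueness is not needed.

\subsection{Concentration on a charged sheet}

Sagdeev's number $M_c$ is the positive root of $e^{M^2/2}=1+M^2$. Write $\vep_c=M_c^{-2}$. It is the point where the increasing function $\vep\ln(1+1/\vep)$ equals $1/2$. We consider sequences of profiles, indexed by $j$, along which
\begin{equation}\label{regime}
\de\ln(1/\vep)\to0,\qquad T\to0,\qquad \vep\to\vep_*\in[0,1).
\end{equation}
This covers the collisionless limit $\mu/\lambda\to0$ at fixed $M$, and also the strong shock limit $M\to\infty$ at fixed $\mu/\lambda$.

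\begin{theorem}\label{thm.sheet}
Assume \eqref{regime}.

{\rm(i)} Let $\vep_*<\vep_c$. Along a subsequence there are points $x_1<x_2$ with $x_2-x_1\to0$, and numbers $\tau>0$, $g\ge0$, such that
\begin{gather*}
\int_{x_1}^{x_2}N\dd x\to\Sigma:=g+\sqrt{2\tau+g^2},\\
[\psi',w'](x_1)\to[\Sigma-g,-\tau],\qquad[\psi',w'](x_2)\to[-g,0].
\end{gather*}
These numbers satisfy
\begin{equation}\label{sagdeev}
1-\tau^2=2\vep_*\ln\frac{1+\vep_*+g^2/2}{\vep_*},\qquad g^2\le\frac{2\tau}3,
\end{equation}
where the right side of the equation is $0$ if $\vep_*=0$. If $T=0$, then $g^2=2\tau/3$. If $T>0$ and $\de\ln(1/T)\to0$, then $g=0$.

{\rm(ii)} Let $\vep_*>\vep_c$. Then $\sup_xN$ stays bounded.
\end{theorem}

For cold ions, \eqref{sagdeev} determines $\tau$ uniquely, with $\tau\to0$ as $M\downarrow M_c$ and $\tau\to1$ as $M\to\infty$. The sheet then has charge $\Sigma=\sqrt{6\tau}$, and the field in front of it is exactly twice as strong as the field behind it.

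Without viscosity, travelling waves were analysed in \cite{Sag,CDMS}, and the peaked wave at the critical speed in \cite{BMW}. Blow-up of the density for cold ions was described in \cite{BKK}. The singularities in \cite{BMW,BKK} are integrable, whereas the limit in Theorem \ref{thm.sheet} contains a Dirac mass through which the ions flow.

\subsection{Dynamical instability of shock profile}

We call $\si$ an \emph{eigenvalue with wave number $k$} if the linearization of \eqref{scaled} at the profile has a nonzero solution equal to $e^{\si t+ikz}$ times a function in $H^1(\R_x)$. Put $K=2\beta/(1+\beta)\in(0,1]$.

\begin{theorem}\label{thm.spec}
Assume \eqref{regime}.

{\rm(i)} Let $\vep_*<\vep_c$, and suppose that $\beta<1$ or $T=0$. Take the subsequence and the numbers $\tau,\Sigma$ constructed in Theorem \ref{thm.sheet}. For any wave numbers $k=k_j$ with
\begin{equation}\label{kreg}
k\to\infty,\qquad R/k\to0,\qquad Tk\to0,\qquad\de\ln k\to0,
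\end{equation}
there are, for large $j$, eigenvalues $\si_j$ with wave number $k_j$ such that
\begin{equation}\label{rate}
\si_j\to\si_*:=\frac{\sqrt{(\Sigma^2-K\tau)^2+4(1-K)\tau^2}-K\tau}{4K}>0.
\end{equation}

{\rm(ii)} Let $\vep_*>\vep_c$ and $\eta>0$. For large $j$ there is no eigenvalue with $\re\si\ge\eta$, at any wave number.
\end{theorem}

In the original units, the growth rate in (i) is asymptotic to $\si_*M^2/\mu$. For $T=0$ and $\beta=1$ one has simply $\si_*=\tau$. The main result is the following.

\begin{theorem}\label{thm.main}
Let $M_0>M_c$ and $0<\beta\le1$. There is $c_0>0$ with the following property. Suppose that
\begin{equation}\label{range}
M\ge M_0,\qquad \frac\mu\lambda\,\frac{\ln M}{M^2}\le c_0,\qquad 0\le T\le c_0\min\Big\{1,\frac{\mu^2}{\lambda^2M^2}\Big\},
\end{equation}
with $T=0$ if $\beta=1$. Then every profile has an eigenvalue with $\re\si\ge c_0$ at some wave number $k>0$.

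Moreover, the profile is nonlinearly orbitally unstable on $\Omega=\R\times(\R/\frac{2\pi}k\mathbb Z)$. That is, for each integer $\ell\ge3$ there are $\theta_0,C>0$ such that, for every small $\theta>0$, some smooth solution of \eqref{scaled} has density and velocity initially within $C\theta$ of those of the profile in $H^\ell(\Omega)$, and at some time $t\le C|\ln\theta|$ they are at $L^2(\Omega)$ distance at least $\theta_0$ from those of every translate of the profile.
\end{theorem}

\begin{remark}
Condition \eqref{range} holds in each of the following cases.
\begin{enumerate}
\item[(a)] $T=0$, $M>M_c$ is arbitrary, and $\mu/\lambda$ is small.
\item[(b)] $T=0$, $\mu$ and $\lambda$ are arbitrary, and $M$ is large.
\item[(c)] $\beta<1$, $T\le c_0$, $M$ is large, and $M\le\mu/\lambda\le c_0M^2/\ln M$.
\end{enumerate}
\end{remark}

\begin{remark}
Theorem \ref{thm.spec} shows that $M_c$ is the exact threshold for growth at a rate of order $1/\mu$. We do not assert stability for $M<M_c$, or instability under planar perturbations. The wavelengths in \eqref{kreg} are shorter than the Debye length. Longer waves, and temperatures beyond \eqref{range}, are not treated.
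\end{remark}

Earlier stability results for these shocks concern small amplitudes. Stability under planar zero-mass perturbations was proved in \cite{DLZ} for $T>0$, and Kang, Kwon and Shim \cite{KKS} removed the zero-mass condition. Shim \cite{Shim} proved spectral stability. Periodic perturbations were treated by Li, Mei and Yuan \cite{LMY}, three-dimensional perturbations by Wu \cite{Wu}, and heat-conducting ions by Duan and Li \cite{DL} and by Li and Yuan \cite{LY}. We know of no earlier proof that a shock profile of \eqref{nsp} can be unstable. The quasi-neutral limit gives no sign of it: that limit is the isothermal Euler system, whose shocks of every strength are uniformly stable in the sense of Majda \cite{Maj}.

\subsection{Idea of the proof of main results}

In the mass coordinate, the derivative of $\de\ln N$ is the viscous stress. A stress of order one therefore compresses the ions into a sheet. If there is no sheet, the stress is small and the profile follows Sagdeev's orbit. For $M>M_c$ that orbit cannot turn back, so a sheet must form.

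A rippled sheet of like charges pushes its ripples outwards, as in the rupture of a charged liquid surface \cite{Ton}. The incoming flow pushes them back. Both forces are proportional to $k$, with coefficients $\Sigma^2/2$ and $K\tau$, so the outcome depends on the exact structure of the sheet. That structure gives $\Sigma^2/2\ge\tau$, and $\Sigma^2/2=3\tau$ for cold ions.

To justify this picture, we write the eigenvalue problem in terms of the Lagrangian displacement, as in \cite{FR}. The unbounded density then enters only as a locally finite measure, or through the bounded pressure $TN$. At the scale $1/k$ the problem converges to an explicit $2\times2$ system, and a contour integral produces the eigenvalue. The passage to nonlinear instability combines a damping estimate in the spirit of \cite{MZ} with the bootstrap of Guo and Strauss \cite{GS}.

\subsection{Organization and notations}

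Section \ref{sec2} contains uniform bounds and the proof of Proposition \ref{prop.ex}. Theorems \ref{thm.sheet}, \ref{thm.spec} and \ref{thm.main} are proved in Sections \ref{sec3}, \ref{sec4} and \ref{sec5}. The damping estimate is proved in the Appendix.

\medskip
\noindent{\it Notations.} In Sections \ref{sec3} and \ref{sec4} the index $j$ is omitted, $o(1)$ refers to $j\to\infty$, and the positive constants $c,C$ do not depend on $j$. A prime on a function denotes $\mathrm d/\mathrm dx$, and $[\![\cdot]\!]$ denotes a jump from left to right.

\section{Existence and bounds for shock profiles}\label{sec2}

A profile satisfies $Nw=\de$. Define
\begin{gather*}
v=\frac\vep N=\frac wm,\qquad E=\psi',\qquad Q=e^\psi-\frac{E^2}2,\qquad P=1+(1+T)\vep,\\
\Theta=P-v-Q,\qquad\Pi=\Theta-TN.
\end{gather*}
The Poisson equation gives $Q'=EN$, and integrating the momentum equation gives $w'=-\Pi$. So $\Pi$ is the viscous stress, $\Theta$ is the sum of the viscous and thermal stresses, and
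\begin{equation}\label{ode}
\psi'=E,\qquad E'=e^\psi-N,\qquad mv'=-\Pi.
\end{equation}
In the mass coordinate $\mathrm dy=N\dd x$, with $\Lambda=\de\ln N$, we have
\begin{equation}\label{mass}
\begin{gathered}
\Lambda_y=\Pi,\qquad E_y=\frac{e^\psi}N-1,\qquad Q_y=E,\qquad \vep\psi_y=vQ_y,\\
\Pi_y=\frac{(v-TN)\Pi}\de-E.
\end{gathered}
\end{equation}
Direct differentiation gives a Lyapunov function:
\begin{equation}\label{lyap}
L=\frac v{2N}+T\ln N+\psi+\frac\Pi N,\qquad L_y=\Pi\Big(\frac1N\Big)_y=-\frac{\Pi^2}{\de N}.
\end{equation}

In this section we let $P$ vary in $(0,1+(1+T)\vep]$, so that $P<2$. An orbit with $\Pi\equiv0$ is an equilibrium. Equilibria have $E=0$ and $e^\psi=N$, and correspond to the roots $v_+\le v_-$ of $v^2-Pv+(1+T)\vep=0$. These roots lie in $[(1+T)\vep,1]$. At an equilibrium, $\vep L=\Phi(v)$ with
\[
\Phi(v)=\frac{v^2}2+(1+T)\vep\ln\frac\vep v .
\]
If $v_->v_+$, then $\Phi(v_-)-\Phi(v_+)=\frac12(v_-^2-v_+^2)-v_-v_+\ln(v_-/v_+)>0$. By LaSalle's principle, every bounded orbit with $\inf v>0$ is therefore an equilibrium or a connection from $v_-$ to $v_+$.

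\begin{lemma}\label{lem.bd}
Let $q=11+2\de$. Every bounded orbit of \eqref{ode} with $\inf v>0$ satisfies
\[
\vep\le e^\psi\le q,\qquad |E|\le\sqrt{2q},\qquad TN\le2,\qquad \vep\le N\le2q\exp\big(8\sqrt{2q}/\de\big).
\]
\end{lemma}

\begin{proof}
The bounds hold at equilibria, so consider a connection. At a minimum of $\psi$ we have $e^\psi\ge N$. Hence $e^\psi\ge\vep/\sup v$ everywhere. If $\sup v>v_-$, then at the maximum of $v$ we have $\Pi=0$ and $\vep L\ge\Phi(v)>\Phi(v_-)$, which contradicts \eqref{lyap}. Thus $v\le1$, $N\ge\vep$ and $e^\psi\ge\vep$.

At a critical point of $Q$ we have $E=0$ and $Q=e^\psi$. Hence $Q>0$ everywhere, and so $E^2<2e^\psi$ and $\Pi<P$. At a maximum of $N$ we have $\Pi=0$, which gives $TN\le2$.

Suppose that $e^\psi$ has a maximum $q_0>q$ at $y_0$. There $E=0$ and $N\ge q_0$. For $t\ge0$, regard all quantities as functions of $t=y_0-y$, and put $H(t)=\Lambda(y_0-t)-\Lambda(y_0)$. Then
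\[
Q_t=-E,\qquad H_t\ge Q-P,\qquad 1-e^{-H/\de}\le E_t\le1 .
\]
For $t\le1$ this gives $Q\ge q_0-\frac12$ and $H\ge\kappa t$, where $\kappa=q_0-P-\frac12>2\de+2P^2$. Hence $E(1)\ge1-\de/\kappa\ge\frac12$ and $H(1)>2P^2$.

For $t\ge1$, as long as $H>0$, we have $E\ge\frac12$ and $Q_t\le-\frac12$. Since $Q>0$, the part of this range where $Q<P$ has length at most $2P$, and there $H_t\ge-P$. So $H$ never vanishes. But then $Q\to-\infty$, a contradiction. This bounds $e^\psi$, and hence $E$.

Finally, $E_y\le-\frac12$ on each component of $\{N>2q\}$. Such a component has length at most $4\sqrt{2q}$ in $y$, and $\Lambda_y\le2$ on it. The upper bound for $N$ follows.
\end{proof}

\noindent{\it Proof of Proposition \ref{prop.ex}.}
For $P=1+(1+T)\vep$ the equilibria are the two end states. Their characteristic equation is
\[
(\kappa^2-N)(m\kappa-1+TN/v)=N^2/v .
\]
Taking imaginary parts shows that it has no root in $i\R\setminus\{0\}$. Zero is not a root, because $v^2\ne(1+T)\vep$. Both equilibria are thus hyperbolic, which gives the exponential convergence.

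By Lemma \ref{lem.bd}, a single compact subset of $\{v>0\}$ is an isolating neighbourhood of the union of all bounded orbits with $\inf v>0$, for all $P\in(0,1+(1+T)\vep]$. The Conley index of this union is therefore independent of $P$ \cite{Con,Smo}. For small $P$ the union is empty, and the index is trivial. If there were no connection at $P=1+(1+T)\vep$, the union would consist of two hyperbolic points. Its index would be a wedge of two spheres, which is not trivial. \qed

\section{Formation of the charged sheet}\label{sec3}

From now on $P=1+(1+T)\vep$. In this section and the next we assume \eqref{regime}, so that $\de\to0$. By Lemma \ref{lem.bd}, $e^\psi$, $\Theta$ and $\Pi$ are uniformly bounded, and $|E|\le C_0$. Fix numbers $Z=Z_j$ with
\[
Z\to\infty,\qquad TZ\to0,\qquad\de\ln Z\to0 .
\]
A \emph{dense interval} is a component $(y_1,y_2)$ of $\{y:N>Z\}$. Its length is bounded, since $E_y=-1+o(1)$ on it. A \emph{sheet} is a sequence of dense intervals, along some subsequence, whose lengths tend to a positive limit and at whose endpoints $E$ and $\psi$ converge.

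\subsection{Structure of a sheet}

\begin{lemma}\label{lem.stress}
{\rm(a)} Wherever $\Theta<0$, one has $\Theta^2\le2C_0\de\ln(N/\vep)$.

{\rm(b)} Let $0<\eta\le1$, and let $y_0$ be a sequence of points with $|\Theta(y_0)|\ge\eta$. For large $j$ there is a dense interval of length at least $c\eta^2$ at distance $o(1)$ from $y_0$, with $c$ independent of $\eta$. If $\Theta(y_0)\le-\eta$, this interval contains $y_0$.
\end{lemma}

\begin{proof}
(a) Let $\Theta(y_0)<0$. As long as $\Theta\le0$ we have $\Pi\le0$, so $v$ is nondecreasing and $\Theta_y=-v_y-E\le C_0$. Therefore $\Lambda_y\le\Theta(y_0)+C_0(y-y_0)$ on $[y_0,y_0+|\Theta(y_0)|/C_0]$. Integrate, and use $\Lambda\ge\de\ln\vep$.

(b) If $\Theta(y_0)\le-\eta$, then (a) gives $\Lambda(y_0)\ge\eta^2/(2C_0)-o(1)$. The claim follows from $|\Lambda_y|\le C$ and $\de\ln Z\to0$.

Let $\Theta(y_0)\ge\eta$. On $I=[y_0,y_0+\eta/(2C_0)]$ we have $P-Q\ge v(y_0)+\eta/2$. Put $\bar v=\max\{v(y_0),\vep/Z\}$. At any point of $I$ with $v\le\bar v$ we have $\Theta\ge\eta/3$. If $v=\bar v$ there, then $N\le Z$, so $\Pi>0$ and $v$ is strictly decreasing. Hence $v\le\bar v$ and $\Theta\ge\eta/3$ on all of $I$. It follows that $\Lambda_y\ge\eta/4$ wherever $N\le Z$ in $I$. Since $\de\ln(Z/\vep)\to0$, the density exceeds $Z$ after a distance $o(1)$ and then stays above $Z$ on $I$.
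\end{proof}

\begin{lemma}\label{lem.sheet}
Let $(y_1,y_2)$ be a sheet of limiting length $\Sigma$.

{\rm(a)} There is $g\in[0,\Sigma/3]$ such that, uniformly on the sheet,
\[
E=\Sigma-g-(y-y_1)+o(1),\qquad e^\psi\to1+\vep_*+\frac{g^2}2,\qquad\Theta=\frac{E^2-g^2}2+o(1).
\]
In particular $\Theta(y_2)\to0$, and $\Theta(y_1)\to\tau:=\Sigma^2/2-g\Sigma\ge\max\{\Sigma^2/6,3g^2/2\}$. If $T=0$, then $g=\Sigma/3$. If $\de\ln(1/T)\to0$, then $g=0$.

{\rm(b)} If $Tk\to0$ and $\de\ln k\to0$ with $k\ge1$, then $N/k\to\infty$ uniformly on $[y_1+\eta,y_2-\eta]$, for each $\eta>0$.
\end{lemma}

\begin{proof}
(a) The sheet has length $O(1/Z)$ in $x$. So on it $\psi$ is constant up to $o(1)$, $v\to0$ and $E_y\to-1$. At $y_2$ we have $\Pi\le0$, that is, $\Theta\le TZ$. Together with Lemma \ref{lem.stress}(a), this gives $\Theta(y_2)\to0$. The three formulas follow, with $-g=\lim E(y_2)$.

Suppose that $g<0$. Since $E_y\ge-1$, for $t\ge0$ we get
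\[
\Lambda_y(y_2+t)\le(P-Q)(y_2+t)\le-|g|t+t^2/2+o(1).
\]
Then $\Lambda(y_2+|g|)\le-|g|^3/3+o(1)$, which contradicts $N\ge\vep$. So $g\ge0$.

For $y$ in the sheet, $\Lambda_y\le\Theta$ gives
\begin{equation}\label{cubic}
\Lambda(y)\ge\Lambda(y_2)-\int_y^{y_2}\Theta\dd y=\tfrac16(E+g)^2(2g-E)+o(1),
\end{equation}
with equality if $T=0$. At $y=y_1$ the left side tends to $0$. Hence $\Sigma\ge3g$, with equality if $T=0$. If $\de\ln(1/T)\to0$, then $\Lambda\le\de\ln(2/T)\to0$, and Lemma \ref{lem.stress}(a) gives $\Theta\ge-o(1)$. Thus $g=0$.

(b) Choose $Z_1$ with $Z_1/k\to\infty$, $TZ_1\to0$ and $\de\ln Z_1\to0$. On the part of the sheet where $E\ge g+\eta$ we have $\Theta\ge c$, so $\Lambda_y\ge c/2$ wherever $N\le Z_1$. Hence $N\ge Z_1$ there, apart from an initial piece of length $o(1)$. This suffices if $g=0$. If $g>0$, take $\eta$ small. By \eqref{cubic}, $\Lambda\ge c$ on the part where $-g+\eta\le E\le2g-\eta$, and the two parts overlap.
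\end{proof}

We call $(\Sigma,\tau,g)$ the \emph{data} of the sheet.

\begin{lemma}\label{lem.order}
If a sheet with data $(\hat\Sigma,\hat\tau,\hat g)$ lies to the right of one with data $(\Sigma,\tau,g)$, then
\[
\ln(1+\vep_*+\hat g^2/2)+\hat\tau^2/8\le\ln(1+\vep_*+g^2/2).
\]
For each $\eta>0$, the number of dense intervals of length at least $\eta$ stays bounded.
\end{lemma}

\begin{proof}
At the endpoints of a sheet, $L=\psi+o(1)$. Move backwards from the left endpoint $\hat y_1$ of the second sheet. As long as $4/\hat\tau\le N\le Z$ and $\hat y_1-y$ is small,
\[
\Pi=P-Q-v-TN\ge\tfrac34\hat\tau-o(1)-C_0(\hat y_1-y)\ge\hat\tau/2 .
\]
So $N$ falls monotonically to $4/\hat\tau$ within a distance $o(1)$, and this stretch lies between the two sheets. By \eqref{lyap}, $L$ drops across it by at least $\frac{\hat\tau}2(\frac{\hat\tau}4-\frac1Z)$. This proves the inequality. The last statement follows by summing it over consecutive sheets, since $g$ is bounded and $\hat\tau\ge\hat\Sigma^2/6$.
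\end{proof}

\subsection{The critical Mach number}

\begin{lemma}\label{lem.turn}
Let $y_0=\sup\{y:E\ge0\text{ on }(-\infty,y)\}$. Then $-\infty<y_0\le+\infty$. At $y_0$ one has $E=0$ and $v\le(1+T)\vep$.
\end{lemma}

\begin{proof}
Consider a point where $E=0$, $E'\le0$ and $e^\psi>\vep$. There $N\ge e^\psi>\vep$. If $\Pi>0$ at this point, the orbit enters the region $\{\Pi>0,\ E<0,\ N>e^\psi\}$. By \eqref{mass} this region is forward invariant and $E$ decreases in it, so $E$ cannot tend to zero. Hence $\Pi\le0$, which gives $P\le\vep/N+(1+T)N$. This says that $(N-\vep)((1+T)N-1)\ge0$, so $N\ge1/(1+T)$.

Near $-\infty$ we have $N<1/(1+T)$, so there is no such point there. Since $e^\psi\ge\vep=e^{\psi(-\infty)}$, it follows that $E\ge0$ near $-\infty$. If $y_0$ is finite, it is a point of the kind just considered. If $y_0=+\infty$, the claim holds at the downstream state.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm.sheet}.}
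(i) For small $\eta>0$, let $y_1$ be the left endpoint of the first dense interval of length at least $\eta$. Put $y_1=+\infty$ if there is none. By Lemma \ref{lem.stress}(b), $|\Theta|\le C\sqrt\eta$ on $(-\infty,y_1-\eta]$ for large $j$. On $(-\infty,y_0]$ the function $Q$ is bounded and nondecreasing from the value $\vep$, and $\vep\dd\psi=(P-Q-\Theta)\dd Q$. Integration gives
\begin{equation}\label{orbit}
\vep\ln\frac{e^\psi}\vep=\frac{1-(P-Q)^2}2+O(\sqrt\eta)+o(1)\qquad\text{for }y\le\min\{y_0,y_1-\eta\}.
\end{equation}

Suppose that $y_0\le y_1-\eta$, which includes the case $y_1=+\infty$. By Lemma \ref{lem.turn}, at $y_0$ the number $e^\psi=Q=P-v-\Theta$ lies within $O(\sqrt\eta)+o(1)$ of $[1,1+\vep]$. The function
\[
F(Q)=\vep\ln\frac Q\vep-\frac{1-(1+\vep-Q)^2}2
\]
has derivative $(Q-1)(Q-\vep)/Q$. On $[1,1+\vep]$ it is therefore at most $F(1+\vep)=\vep\ln(1+1/\vep)-\frac12$, and this is at most $-c$ because $\vep_*<\vep_c$. For small $\eta$ this contradicts \eqref{orbit}.

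Hence $y_1$ is finite and $y_0>y_1-\eta$. Since $Q_y$ and $\vep\psi_y$ are bounded, \eqref{orbit} also holds at $y_1$. By Lemma \ref{lem.sheet}, along any subsequence on which this dense interval is a sheet, its data satisfy the equation in \eqref{sagdeev} up to $O(\sqrt\eta)$. Since $g^2\le2\tau/3$ and $\vep_*<\vep_c$, this forces $\tau\ge\tau_0>0$, with $\tau_0$ independent of the small number $\eta$. So $\Sigma\ge\sqrt{2\tau_0}$, and any two small values of $\eta$ select the same interval for large $j$. Letting $\eta\to0$ gives \eqref{sagdeev}. The other assertions follow from Lemma \ref{lem.sheet}, with $x_1,x_2$ the endpoints of this interval.

(ii) We have $L\le L(-\infty)=\frac1{2\vep}+(1+T)\ln\vep$, and $\vep e^{1/(2\vep)}\le1+\vep-c$ because $\vep_*>\vep_c$. At the endpoints of a sheet we would have $L\ge\ln(1+\vep)-o(1)$. So there is no sheet, and $\Theta\to0$ uniformly by Lemma \ref{lem.stress}(b). At a maximum of $N$ we have $\Pi=0$, and \eqref{lyap} gives $e^\psi\le\vep e^{1/(2\vep)}$. Hence $v\ge P-e^\psi-\Theta\ge c/2$ there, and $N$ is bounded. \qed

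\medskip
We call the sheet found in (i) the \emph{leading sheet}, and from now on $(\Sigma,\tau,g)$ denotes its data. No sheet lies to its left, so every sheet has $\hat g\le g$ by Lemma \ref{lem.order}. Lemmas \ref{lem.stress}(b) and \ref{lem.sheet}(a) then give
\begin{equation}\label{lower}
\inf_\R\Theta\ge-g^2/2-o(1).
\end{equation}

\section{Spectral instability of shock profiles}\label{sec4}

\subsection{Reformulation}

Write the perturbation of $(N,\bw,\psi)$ as $e^{\si t+ikz}(\rho,(U_1,iU_2),\chi)(x)$. The linearized equations are
\begin{equation}\label{lin}
\left\{\begin{aligned}
&\si\rho+(w\rho)'+(NU_1)'-kNU_2=0,\\
&R\big[N(\si U_1+wU_1'+w'U_1)+ww'\rho\big]+T\rho'\\
&\qquad\qquad=U_1''-\beta k^2U_1-(1-\beta)kU_2'-E\rho-N\chi',\\
&RN(\si U_2+wU_2')+Tk\rho=\beta U_2''-k^2U_2+(1-\beta)kU_1'-kN\chi,\\
&-\chi''+(k^2+e^\psi)\chi=\rho .
\end{aligned}\right.
\end{equation}
After eliminating $\chi$, this is the eigenvalue problem for an operator $\CA_k$ on $H^1(\R)^3$. By standard hyperbolic-parabolic theory, $\CA_k$ generates a strongly continuous semigroup.

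\begin{lemma}\label{lem.fred}
For each profile and each $k$, the operator $\si-\CA_k$ is Fredholm of index zero when $\re\si>0$. The spectrum in this half-plane consists of isolated eigenvalues. The corresponding eigenfunctions belong to every $H^\ell$, and so do solutions of the resolvent equation with smooth, compactly supported data.
\end{lemma}

\begin{proof}
Since $\inf w>0$, \eqref{lin} is a first-order system for $(\rho,U,U',\chi,\chi')$ whose coefficients converge exponentially at $\pm\infty$. Such a system is Fredholm when its two limiting matrices are hyperbolic \cite{Pal,San}. At an end state, a plane wave with real wave vector $\xi$, density amplitude $\rho$ and velocity amplitude $\mathbf U$ satisfies
\[
\re\si\Big[RN|\mathbf U|^2+\Big(\frac TN+\frac1{|\xi|^2+N}\Big)|\rho|^2\Big]+\beta|\xi|^2|\mathbf U|^2+(1-\beta)|\xi\cdot\mathbf U|^2=0.
\]
So both matrices are hyperbolic for $\re\si>0$. The operator is invertible for large real $\si$, and the analytic Fredholm theorem applies. The regularity follows by differentiating the system.
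\end{proof}

Until Section \ref{sec.sub}, we assume the hypotheses of Theorem \ref{thm.spec}(i). For a solution of \eqref{lin} with $\re\si>0$, define the displacement $(a,b)$ as the bounded solution of
\[
(\si+w\pa_x)(Na)=NU_1,\qquad(\si+w\pa_x)b=U_2 .
\]
The first equation of \eqref{lin} is then equivalent to $\rho=-(Na)'+kNb$. Choose any centres $x_j$, and put
\begin{gather*}
s=k(x-x_j),\qquad\pa=\pa_s,\qquad\nu=N/k,\qquad p=TN,\qquad r=R/k\to0,\\
D=\si+kw\pa=\si+\de\pa_y .
\end{gather*}
Thus $\nu\dd s=\mathrm dy$, $kw=\de/\nu$ and $\pa(kw)=-\Pi$. From Section \ref{sec2},
\begin{equation}\label{coef}
\pa v=-r\de\Pi,\qquad\pa\Theta=r\de\Pi-E\nu,\qquad\pa E=k^{-1}e^\psi-\nu .
\end{equation}
Since $p=Tk\nu$ and $Tk\to0$, it follows that, uniformly in $s$,
\begin{equation}\label{local}
\int_s^{s+1}(\nu+|\pa\Theta|)\le C,\qquad\int_s^{s+1}p\to0,\qquad0\le p\le2 .
\end{equation}

Introduce
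\[
V=Da,\qquad W=U_1+pa,\qquad G=\pa W-(\pa\Theta)a,\qquad\zeta=\pa\chi-\nu a .
\]
Since $U_1=V+\Pi a$ and $\pa V=D\pa a-\Pi\pa a$, we have
\begin{equation}\label{kin}
W=V+\Theta a=(D+\Theta)a,\qquad U_2=Db,\qquad G=\pa V+\Theta\pa a=(D+p)\pa a .
\end{equation}
Divide the last three equations of \eqref{lin} by $k^2$, and substitute $\rho=k^2(\nu b-\pa(\nu a))$. They become
\begin{align}
&\pa\chi=\zeta+\nu a,\qquad\pa\zeta=(1+k^{-2}e^\psi)\chi-\nu b,\label{e0}\\
&\pa\big[G-(1-\beta)U_2-pb\big]-\beta U_1\notag\\
&\qquad\qquad=\nu\zeta-(\pa\Theta)b+k^{-1}e^\psi\nu a+r(\si\nu V+\de\pa V)+\nu f,\label{e1}\\
&\pa\big[\beta\pa U_2+(1-\beta)U_1+pa\big]-U_2-pb=\nu\chi+r(\si\nu U_2+\de\pa U_2),\label{e2}
\end{align}
with $f=0$. We have included a force $\nu f$, $f\in C_c^\infty(\R)$, for later use. To check \eqref{e1}, note that the electric terms are
\[
-k^{-2}(E\rho+N\chi')=\pa(E\nu a)-k^{-1}e^\psi\nu a-E\nu b-\nu\zeta,
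\]
and that the inertial terms equal $r[\si\nu V+\de\pa V+\de\pa(\Pi a)-\de\Pi b]$. Then replace $E\nu$ by $r\de\Pi-\pa\Theta$.

\subsection{A priori estimates}

Here $\|\cdot\|$ is the supremum norm on $\R$. We consider solutions of \eqref{kin}--\eqref{e2} for which $(\rho,U)$ lies in every $H^\ell$.

\begin{lemma}\label{lem.apriori}
Let $\si$ range over a compact subset of $\{\re\si>g^2/2\}$, and put $X=\|W\|+\|U_2\|+\|f\|$. For large $j$,
\[
\|[a,b,V,U_1,\chi,\zeta]\|+\|[G,\pa a,\pa V,\pa U_2]\|\le CX.
\]
\end{lemma}

\begin{proof}
If $h$ is bounded and $\re\si+\gamma(s)\ge c$, then integration along the flow gives $\|h\|\le c^{-1}\|(D+\gamma)h\|$. By \eqref{kin} and \eqref{lower}, therefore,
\[
\|[a,b,V,U_1]\|\le CX,\qquad\|[\pa a,\pa V]\|\le C\|G\| .
\]
By \eqref{e0},
\[
\pa(\chi\pm\zeta)=\pm(\chi\pm\zeta)+\nu(a\mp b)\pm k^{-2}e^\psi\chi .
\]
So $\chi\pm\zeta$ is the convolution of the last two terms with a one-sided exponential, and \eqref{local} gives $\|[\chi,\zeta]\|\le CX$.

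Consider any interval of length one. By \eqref{local}, the means of $G=\pa W-(\pa\Theta)a$ and of $\pa U_2$ over it are $O(X)$. By \eqref{e1} and \eqref{e2}, their oscillations over it are at most $CX+Cr\de\|[\pa V,\pa U_2]\|$. Hence
\[
\|[G,\pa U_2]\|\le CX+Cr\de\|[G,\pa U_2]\|,
\]
and the last term can be absorbed.
\end{proof}

\subsection{The limit problem}

\begin{lemma}\label{lem.window}
For any centres $x_j$, one of the following holds along a subsequence.

{\rm(A)} The mass $\int\nu\dd s$ of each bounded interval tends to zero, and $\Theta$ converges locally uniformly to a constant.

{\rm(B)} There are a point $s_0$ and a sheet $(y_1,y_2)$, with data $(\hat\Sigma,\hat\tau,\hat g)$, such that $y(s)-y_1\to0$ and $\Theta\to\hat\tau$ for $s<s_0$, while $y(s)-y_2\to0$ and $\Theta\to0$ for $s>s_0$. The convergence is locally uniform away from $s_0$.
\end{lemma}

\begin{proof}
If the mass of each bounded interval tends to zero, (A) follows from \eqref{coef}. Otherwise, along a subsequence, some bounded interval has mass at least $c$. Then $N\ge ck$ somewhere in it. By \eqref{coef}, on every bounded $s$-interval we have $v\to0$, $\psi$ is constant up to $o(1)$, and $E=\text{const}-y+o(1)$. Hence $\Theta=P-e^\psi+E^2/2+o(1)$ is, up to $o(1)$, a nondegenerate parabola in $y$.

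Consequently, any $y$-interval of length at least $c$ which corresponds to bounded $s$ has a subinterval of fixed length on which $|\Theta|$ is bounded below. By Lemma \ref{lem.stress}(b), it overlaps a sheet in positive length. By Lemma \ref{lem.sheet}(b) and $\mathrm ds=\mathrm dy/\nu$, that sheet, less arbitrarily short end pieces, shrinks to a point $s_0$.

If a bounded $s$-interval carried any further mass in the limit, the same argument would produce a second sheet at bounded $s$. This is impossible. Indeed, $E$ is decreasing there up to $o(1)$, whereas by Lemma \ref{lem.sheet} each sheet begins with $\lim E>0$ and ends with $\lim E\le0$. This proves the statement about $y(s)$. The limits of $\Theta$ follow from \eqref{coef} and Lemma \ref{lem.sheet}.
\end{proof}

\begin{lemma}\label{lem.limit}
Let $\si_j\to\si$ with $\re\si>g^2/2$. Consider solutions with $X\le C$ whose forces $f_j$ converge uniformly to $f$, and a subsequence as in Lemma \ref{lem.window}.

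In case {\rm(A)}, $W$ and $U_2$ tend to zero locally uniformly.

In case {\rm(B)}, every limit point $(A,B)$ of $(a,U_2/\si)(s_0)$ satisfies
\begin{equation}\label{matrix}
\begin{pmatrix}2K\si+K\hat\tau-\hat\Sigma^2/2&\hat\tau\\(1-K)\hat\tau&2K\si+\hat\Sigma^2/2\end{pmatrix}
\begin{pmatrix}A\\B\end{pmatrix}=\begin{pmatrix}-\hat\Sigma f(s_0)\\0\end{pmatrix}.
\end{equation}
If $f=0$ and this matrix is invertible, then $W$ and $U_2$ tend to zero locally uniformly.
\end{lemma}

\begin{proof}
By Lemma \ref{lem.apriori}, $a$, $V$ and $U_2$ are uniformly Lipschitz. After passing to a subsequence, they converge locally uniformly. Then $W=V+\Theta a$ converges locally uniformly as well, except at $s_0$ in case (B). By \eqref{local}, $pa$ and $pb$ tend to zero in $L^1_{\rm loc}$, so $U_1$ has the same limit as $W$. We denote the limits by the same letters.

Away from $s_0$ we have $\nu\to0$ and $\pa\Theta\to0$ in $L^1_{\rm loc}$. So $G$ converges weakly to $\pa U_1$, and \eqref{e1}--\eqref{e2} become
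\begin{equation}\label{lame}
\pa^2U_1-\beta U_1-(1-\beta)\pa U_2=0,\qquad\beta\pa^2U_2-U_2+(1-\beta)\pa U_1=0 .
\end{equation}
The characteristic polynomial is $\beta(\kappa^2-1)^2$. Thus \eqref{lame} has no nonzero bounded solution on $\R$, which settles case (A).

In case (B), take $s_0=0$. We determine the conditions at $0$ in three steps.

\medskip
\noindent\underline{Step 1}: the boundary values. Inside the sheet $kw=\de/\nu\to0$, by Lemma \ref{lem.sheet}(b). Since $V=\si a+kw\pa a$ and $\pa a$ is bounded, $V(0)=\si A$. Hence
\begin{equation}\label{trace}
U_1(0-)=(\si+\hat\tau)A,\qquad U_1(0+)=\si A,\qquad U_2(0)=\si B .
\end{equation}
Also $b(y)=\int_0^\infty e^{-\si_jt}U_2(y-\de t)\dd t\to B$ at interior points of the sheet. It follows from \eqref{coef} that $\nu a$, $\nu b$ and $(\pa\Theta)b$ converge weakly to Dirac masses at $0$, of weights $\hat\Sigma A$, $\hat\Sigma B$ and $-\hat\tau B$.

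\medskip
\noindent\underline{Step 2}: the electric force. By \eqref{e0}, $\chi$ and $\zeta$ have locally bounded variation, so we may assume that they converge pointwise. For $\pm s>0$ the limits are $\chi=c_\pm e^{-|s|}$ and $\zeta=\mp c_\pm e^{-|s|}$, where
\[
c_+-c_-=\hat\Sigma A,\qquad c_++c_-=\hat\Sigma B .
\]
Inside the sheet, \eqref{e0} shows that $\chi$ and $\zeta$ converge to affine functions of $y$, with slopes $A$ and $-B$. Their means over the sheet are thus the averages of their one-sided limits. So $\nu\zeta$ and $\nu\chi$ converge to Dirac masses of weights $-\hat\Sigma^2A/2$ and $\hat\Sigma^2B/2$. The terms of \eqref{e1}--\eqref{e2} containing $r$ or $k^{-1}$ tend to zero, and $G$ is bounded. Therefore
\begin{equation}\label{jump}
\begin{aligned}
[\![\pa U_1]\!]&=-\tfrac12\hat\Sigma^2A+\hat\tau B+\hat\Sigma f(0),\\
\beta[\![\pa U_2]\!]+(1-\beta)[\![U_1]\!]&=\tfrac12\hat\Sigma^2B .
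\end{aligned}
\end{equation}

\noindent\underline{Step 3}: the viscous force. The bounded solution of \eqref{lame} on $s>0$ with boundary value $(d_+,d_0)$ is
\[
U_1=(d_++d_1s)e^{-s},\qquad U_2=(d_0-d_1s)e^{-s},\qquad d_1=(1-K)(d_++d_0).
\]
The solution on $s<0$ with boundary value $(d_-,d_0)$ follows from the symmetry $(s,U_1)\mapsto(-s,-U_1)$. We obtain
\begin{align*}
[\![\pa U_1]\!]&=-K(d_++d_-),\\
\beta[\![\pa U_2]\!]+(1-\beta)[\![U_1]\!]&=(1-K)(d_+-d_-)-2Kd_0 .
\end{align*}
Inserting \eqref{trace} and comparing with \eqref{jump} gives \eqref{matrix}.

\medskip
If $A=B=0$, the limit $U$ vanishes on both half-lines. Near $0$ we also have $|W|\le|V|+C|a|\le C|s|+o(1)$. So $W$ and $U_2$ tend to zero locally uniformly.
\end{proof}

\subsection{Construction of the unstable eigenvalue}

\noindent{\it Proof of Theorem \ref{thm.spec}{\rm(i)}.}
The determinant of the matrix in \eqref{matrix} is
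\[
\hat\Delta(\si)=\big(2K\si+\hat\Sigma^2/2\big)\big(2K\si+K\hat\tau-\hat\Sigma^2/2\big)-(1-K)\hat\tau^2 .
\]
It has one negative root and one nonnegative root $\hat\si$, and $\hat\si\le C\hat\Sigma^2$. For the leading sheet we write $\Delta$ for the determinant, and its nonnegative root is $\si_*$ of \eqref{rate}. Since $\Sigma^2/2-\tau=g\Sigma\ge3g^2$,
\[
\si_*\ge\frac{\Sigma^2/2-K\tau}{2K}\ge\frac{3g^2}2+\frac{(1-K)\tau}2 .
\]
This is positive, because $K<1$ if $\beta<1$, and $g>0$ if $T=0$. It also shows that $\si_*/2>g^2/2$.

Suppose that, along a subsequence, a fixed neighbourhood of $\si_*$ contains no eigenvalue. Choose $\eta>0$ so that $\hat\si\le\si_*/2$ whenever $\hat\Sigma\le\eta$. By Lemma \ref{lem.order}, we may assume that the number of dense intervals of length at least $\eta$ is constant, and that each of them is a sheet. Then only finitely many values $\hat\si>\si_*/2$ can occur, along any further subsequence. Take a circle $\Gamma$ centred at $\si_*$, of radius less than $\si_*/2$, which avoids these values and whose closed disc lies in the neighbourhood.

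Let $x_j$ correspond to the midpoint of the leading sheet, and fix $f\in C_c^\infty(\R)$ with $f(0)=1$. By Lemma \ref{lem.fred}, the forced problem \eqref{kin}--\eqref{e2} has a solution that is analytic in $\si$ on the closed disc. In particular,
\begin{equation}\label{cauchy}
\oint_\Gamma a_j(0;\si)\dd\si=0 .
\end{equation}

We claim that $\|W\|+\|U_2\|$ is bounded, uniformly in $\si\in\Gamma$ and large $j$. Otherwise, choose $\si_j\in\Gamma$ at which it tends to infinity, and divide the solution by it. The force then tends to zero. Move the centre to a point where $|W|+|U_2|\ge\frac14$. By the choice of $\Gamma$, the matrix in \eqref{matrix} is invertible for every sheet that can occur. Lemma \ref{lem.limit} therefore gives $W,U_2\to0$ at the new centre, a contradiction.

With the original centres we are in case (B), with the leading sheet and $s_0=0$. By Lemmas \ref{lem.apriori} and \ref{lem.limit}, $a_j(0;\si)$ converges boundedly on $\Gamma$ to
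\[
A(\si)=-\frac{\Sigma\,(2K\si+\Sigma^2/2)}{\Delta(\si)} .
\]
This function has exactly one pole inside $\Gamma$. The pole is simple and has nonzero residue, which contradicts \eqref{cauchy}. \qed

\subsection{Subcritical shocks}\label{sec.sub}

\noindent{\it Proof of Theorem \ref{thm.spec}{\rm(ii)}.}
By Theorem \ref{thm.sheet}(ii), $c\le N\le C$, and hence $v-TN\ge c$. At an extremum of $\Pi$, \eqref{mass} gives $(v-TN)\Pi=\de E$. So $|w'|=|\Pi|\le C\de$, and both $N'=N^2\Pi/\de$ and $Rww'=-\vep\Pi/(\de N)$ are bounded. Moreover $R=\vep/\de^2\to\infty$.

Let $\re\si\ge\eta$, and put $Y^2=\|U'\|_{L^2}^2+(1+k^2)\|U\|_{L^2}^2$. Testing the first and last equations of \eqref{lin} with $\bar\rho$ and $\bar\chi$ gives
\[
\|\rho\|_{L^2}+\|\chi'\|_{L^2}+|k|\,\|\chi\|_{L^2}\le C_\eta Y .
\]
Testing the momentum equations with $\bar U$, and using $Nw=\de$, gives
\[
c\eta R\|U\|_{L^2}^2+\beta Y^2\le C_\eta Y\big(\|U\|_{L^2}+TY\big)
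\]
for large $j$. Since $R\to\infty$ and $T\to0$, this forces $Y=0$, and then $\rho=0$. \qed

\section{Nonlinear instability of shock profiles}\label{sec5}

\subsection{Choice of the wave number}

Suppose that the first assertion of Theorem \ref{thm.main} fails. Then there are profiles satisfying \eqref{range} with $c_0=c_j\to0$ which have no eigenvalue with $\re\si\ge c_j$ and $k>0$. Along a subsequence they satisfy \eqref{regime} with $\vep_*<\vep_c$. Take
\[
k=\max\{1,R\}\cdot\min\{c_j^{-1/2},\de^{-1}\}.
\]
Since $T\max\{1,R\}\le c_j$ and $R\le\de^{-2}$, this choice satisfies \eqref{kreg}. Theorem \ref{thm.spec}(i) gives a contradiction.

For the rest of the paper, fix a profile that has an unstable eigenvalue with wave number $k>0$. Constants may now depend on this profile.

\subsection{Semigroup bound}

Let $\CW=(\rho,U)$ be the perturbation of the density and velocity on $\Omega$. Let $\CA$ be the linearized operator on $H^1(\Omega)$. On the Fourier mode $e^{ilkz}$, $l\in\mathbb Z$, it reduces to $\CA_{lk}$. The following damping estimate is proved in the Appendix.

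\begin{lemma}\label{lem.damp}
For each integer $\ell\ge1$ and each $\eta>0$ there is an equivalent inner product $\langle\cdot,\cdot\rangle_\ell$ on $H^\ell(\Omega)$ such that
\[
2\re\langle\CA\CW,\CW\rangle_\ell+c\|U\|_{H^{\ell+1}}^2\le\eta\langle\CW,\CW\rangle_\ell+C\|\CW\|_{L^2}^2 .
\]
\end{lemma}

Let $(\si-\CA)\CW=F$ with $\re\si\ge\eta$. The lemma with $\ell=1$ gives
\[
\|\rho\|_{H^1}+\|U\|_{H^2}\le C\big(\|\CW\|_{L^2}+\|F\|_{H^1}\big).
\]
On the mode $l$, the equation and the $H^1$ norm give
\[
(|\si|+|l|)\|\CW\|_{L^2}\le C\big(\|\rho\|_{H^1}+\|U\|_{H^2}+\|F\|_{L^2}\big).
\]
Hence $\|\CW\|_{H^1}\le C\|F\|_{H^1}$ when $|\si|+|l|$ is large. By Lemma \ref{lem.fred}, the spectrum of $\CA$ in $\{\re\si\ge\eta\}$ consists of finitely many eigenvalues. So there is an eigenvalue $\si_0$ of maximal real part $\omega>0$, with an eigenfunction $\CW_0$ in every $H^\ell$. Moreover, the resolvent is uniformly bounded on $\{\re\si\ge3\omega/2\}$. By the Gearhart-Pr\"uss theorem \cite{Pru}, such a bound in a Hilbert space implies
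\begin{equation}\label{semi}
\|e^{t\CA}\|_{H^1\to H^1}\le Ce^{3\omega t/2}.
\end{equation}

\subsection{Growth of solutions}

\noindent{\it Proof of Theorem \ref{thm.main}.}
It remains to prove the nonlinear statement. Let $\ell\ge3$. Since $e^\psi\ge\vep$, the implicit function theorem solves the Poisson equation for the potential perturbation in $H^{\ell+2}$, as a smooth function of small $\rho\in H^\ell$. The perturbation then satisfies $\pa_t\CW=\CA\CW+\CN$, where $\CN=(-\dv(\rho U),\CN_2)$ and, for $\CW$ small in $H^\ell$,
\[
\|\CN\|_{H^1}\le C\|\CW\|_{H^3}^2,\qquad\|\CN_2\|_{H^{\ell-1}}\le C\|\CW\|_{H^\ell}\big(\|\rho\|_{H^\ell}+\|U\|_{H^{\ell+1}}\big).
\]
Local solutions exist by the usual iteration for compressible viscous flow \cite{MN}, in which the potential is a lower-order term. They continue as long as $\|\CW\|_{H^\ell}$ is small.

In $\langle\CN,\CW\rangle_\ell$, move one derivative off $\CN_2$, and integrate the top-order term $U\cdot\nabla\pa^\alpha\rho$ by parts. This gives
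\[
|\langle\CN,\CW\rangle_\ell|\le C\|\CW\|_{H^\ell}\big(\|\rho\|_{H^\ell}^2+\|U\|_{H^{\ell+1}}^2\big).
\]
Thus Lemma \ref{lem.damp} with $\eta=\omega/2$ yields, for small solutions,
\begin{equation}\label{nl}
\frac{\mathrm d}{\mathrm dt}\langle\CW,\CW\rangle_\ell\le\omega\langle\CW,\CW\rangle_\ell+C\|\CW\|_{L^2}^2 .
\end{equation}

Take $\CW(0)=\theta\re\CW_0$, with $\CW_0$ real if $\si_0$ is real. As long as $\|\CW\|_{H^\ell}$ is small and $\|\CW\|_{H^1}\le2\theta e^{\omega t}\|\CW_0\|_{H^1}$, inequality \eqref{nl} gives $\|\CW\|_{H^\ell}\le C\theta e^{\omega t}$. Duhamel's formula and \eqref{semi} then give
\begin{equation}\label{approx}
\|\CW(t)-\theta\re(e^{\si_0t}\CW_0)\|_{H^1}\le C\theta^2e^{2\omega t}.
\end{equation}
By continuity, both conditions persist up to the time $t_\theta$ at which $\theta e^{\omega t_\theta}=\theta_1$, where $\theta_1$ is any sufficiently small number independent of $\theta$.

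Let $S=(N,(w,0))$ denote the profile. The real span of $\re\CW_0$ and $\operatorname{Im}\CW_0$ is invariant under $\CA$, and $\CA$ is invertible on it, whereas $\CA S'=0$. By \eqref{approx}, the $L^2$ distance from $\CW(t_\theta)$ to the line $\R S'$ is therefore at least $c\theta_1-C\theta_1^2$.

Now consider a translate $S(\cdot+h)$. We have $\|S(\cdot+h)-S\|_{L^2}\ge c\min\{|h|,1\}$ and $\|\CW(t_\theta)\|_{L^2}\le C\theta_1$. So if $|h|\ge C_1\theta_1$, with $C_1$ large, the solution is at distance at least $\theta_1$ from this translate. If $|h|\le C_1\theta_1$, then $S(\cdot+h)-S=hS'+O(\theta_1^2)$ in $L^2$, and the distance is at least $c\theta_1-C\theta_1^2$. Fixing $\theta_1$ small completes the proof. \qed

\section{Appendix}

\noindent{\it Proof of Lemma \ref{lem.damp}.}
Write $\pa^\alpha=\pa_x^{\alpha_1}\pa_z^{\alpha_2}$, and let $|\cdot|_\ell$ denote the $H^\ell$ norm. For $0<\kappa\le1$, define
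\[
\langle\CW,\CW\rangle_\ell=\sum_{|\alpha|\le\ell}\int_\Omega w^{2\alpha_1}\Big(\frac{T+\kappa}N|\pa^\alpha\rho|^2+RN|\pa^\alpha U|^2\Big).
\]
For $|\alpha|=\ell$, the two components of $\pa^\alpha\CA\CW$ are, up to remainders measured in $L^2$,
\begin{gather*}
-w\pa_x\pa^\alpha\rho-(\alpha_1+1)w'\pa^\alpha\rho-N\dv\pa^\alpha U+O(|\rho|_{\ell-1}+|U|_\ell),\\
(RN)^{-1}\big(\CL\pa^\alpha U-T\nabla\pa^\alpha\rho\big)+O(|\rho|_\ell+|U|_{\ell+1}).
\end{gather*}
The weight of $|\pa^\alpha\rho|^2$ is a constant multiple of $w^{2\alpha_1+1}$, because $Nw=\de$. So the first two terms cancel exactly after integration by parts. The terms proportional to $T$ that couple $\pa^\alpha\rho$ and $\dv\pa^\alpha U$ cancel up to lower order. The operator $-\CL$ is strongly elliptic. The terms with $|\alpha|<\ell$ are of lower order. Hence
\begin{multline*}
2\re\langle\CA\CW,\CW\rangle_\ell\le-c|U|_{\ell+1}^2+C\kappa|\rho|_\ell|U|_{\ell+1}\\
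+C\big(|\rho|_\ell+|U|_{\ell+1}\big)\big(|\rho|_{\ell-1}+|U|_\ell\big),
\end{multline*}
with $c$ and $C$ independent of $\kappa$. Since $\langle\CW,\CW\rangle_\ell\ge c\kappa|\rho|_\ell^2$, the second term on the right is at most $\frac c4|U|_{\ell+1}^2+C\kappa\langle\CW,\CW\rangle_\ell$. Choose $\kappa$ so that $C\kappa\le\eta/2$. Then interpolate $|\rho|_{\ell-1}$ and $|U|_\ell$ between the top norms and $L^2$. \qed

\end{document}
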